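\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ts}{\par\medskip\noindent{\bf Proof.}\ }
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tC}{{\tilde C}}
\newcommand{\Ga}{G^{\rm alg}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Triality and Hodge classes on special quaternionic Pryms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Geemen and Verra proved the Hodge conjecture for the general member of a
$6$-dimensional family of abelian $8$-folds with an action of Hamilton's
quaternions. We prove Grothendieck's general Hodge conjecture for all powers of
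every member of that family, and of the analogous family for the quaternion
algebra of discriminant $3$. We also prove the Hodge conjecture for all powers
of every $16$-dimensional Prym variety of an unramified dicyclic cover of a
genus three curve, and a partial result in arbitrarily large dimension. The
proofs rest on one cycle of codimension two. It comes from the tetragonal
construction and realizes the triality of $Spin(8)$.
\end{abstract}

\maketitle

Abelian $8$-folds with multiplication by a definite quaternion algebra over
$\QQ$ move in $6$-dimensional families. Van Geemen and Verra \cite{vGV} showed
that one such family is dominated by Prym varieties of unramified covers of
genus three curves, with the quaternion group as Galois group. Using work of
Schoen \cite{S} and Abdulali \cite{A1}, they deduced the Hodge conjecture for
its general member, whose Hodge group is $SO(8)$. The special members have more
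Hodge classes. Examples are the classes of codimension two on the $8$-folds of
$so(7)$-type, whose algebraicity is left as a problem in \cite{vGV}.

Our main result, Theorem \ref{main}, is that \emph{the general Hodge
conjecture holds for all powers of every member of this family}. The same is
true for the corresponding family for the quaternion algebra of discriminant
$3$. The method applies to unramified covers of genus three curves with any
dicyclic Galois group, of order $4m$ say. Their Pryms have dimension
$4\varphi(2m)$, and a quaternion algebra with center
$E=\QQ(\cos(\pi/m))$ acts on them. In Theorem \ref{main2} we show, again with
no generality assumption, that \emph{all $E$-multilinear Hodge classes on their
powers are algebraic}, and that \emph{the Hodge conjecture holds for all their
powers if $m\leq 6$}. For $m=4,5,6$ these Pryms are $16$-folds.

There has been much progress since \cite{vGV}. Markman \cite{Ma} proved that
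Weil classes are algebraic on abelian $4$-folds and on $6$-folds of split Weil
type. Floccari \cite{Fl} obtained the Hodge conjecture for all powers of Weil
$4$-folds of discriminant one. The preprints \cite{O1} treat abelian varieties
of CM type (see also \cite{Mi}), powers of split Weil $6$-folds, and very
general abelian covers of curves. These results cover some of the special
members above, but no simple one which is not of CM type. Proofs for Weil
classes on split $8$-folds and for the Kuga-Satake correspondence of all K3
surfaces were announced and then withdrawn \cite{O2}. We use none of the results
in this paragraph.

To a Prym $P$ we attach a second abelian variety $P'$, by means of Donagi's
tetragonal construction \cite{Do} (section \ref{tetra}). In section \ref{tri} we
find a cycle which makes $H^1(P')$ a half spin representation of the orthogonal
Lie algebra acting on $H^1(P)$. As in Paranjape's work on Kuga-Satake varieties
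\cite{P}, it comes from a surface covered by a product of two curves. The choice
of the surface was suggested by Lysenko's theta sheaves \cite{Ly}, and the
Clifford relation follows from Fay's trisecant identity. For the Hodge theory of
such pairs of $8$-folds see \cite{KSTT} and \cite[section 6]{vGV}.

In section \ref{groups} we show that this cycle and the endomorphisms of
$P\times P'$ cut out the Hodge group. This builds on Zarhin's description of
Hodge groups of K3 type \cite{Z}, and on the idea of trading Hodge classes for
endomorphisms of a Kuga-Satake variety, used by Schlickewei \cite{Sch} and
Varesco \cite{Va}. We do not settle the Hodge conjecture for all abelian
varieties of quaternion type; see \ref{open} for what remains.

\section{Dicyclic covers and their Pryms}

\subsection{Split quaternion type.}\label{split}
Let $F$ be a definite quaternion algebra over $\QQ$. A polarized complex abelian
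variety $(P,\psi)$ is of quaternion type for $F$ if $F$ acts on it up to isogeny
and the Rosati involution induces the canonical involution of $F$. We call it
\emph{split} if $H_1(P,\QQ)$ has a Lagrangian $F$-subspace. The skew-hermitian
form attached to $\psi$ is then hyperbolic, so $(H_1(P,\QQ),\psi)$ depends only
on $F$ and $\dim P$. If $\dim P=8$, the compatible complex structures form a
connected domain of dimension $6$ \cite[section 9.5]{BL}. Thus, up to isogeny,
the split $8$-folds for $F$ are the members of one irreducible $6$-dimensional
family.

\subsection{Algebraic tensors.}\label{galg}
A complex cohomology class is called algebraic if it is a $\CC$-linear
combination of cycle classes. For rational classes this is the usual notion. For
a polarized abelian variety $A$, we view tensors in $H^1(A,\CC)$ and its dual as
classes on powers of $A$. Let
$$
G\subset \Ga\subset Sp(H^1(A,\CC))
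$$
be the complex Hodge group, which is connected and reductive, and the group
fixing all algebraic tensors. \emph{Every $\Ga$-invariant class on a power of
$A$ is algebraic.} Indeed, the standard conjectures hold for complex abelian
varieties \cite{Li}, so their homological motives form a semisimple Tannakian
category \cite[Chapters 5, 6]{An}. In particular, $G=\Ga$ implies the Hodge
conjecture for all powers of $A$. By the Lefschetz $(1,1)$ theorem, the
$G$-invariant endomorphisms of $H^1(A,\CC)$ and the $G$-invariant bilinear forms
on it are always $\Ga$-invariant.

\subsection{Dicyclic Pryms.}\label{dic}
For $m\geq2$ let
$$
Q_{4m}=\langle\, a,b:\ a^{2m}=1,\ b^2=a^m,\ bab^{-1}=a^{-1}\,\rangle .
$$
Let $\tC\to C$ be a connected unramified Galois cover with group $Q_{4m}$ of a
smooth curve of genus $3$. The curve $D=\tC/\langle a\rangle$ has genus $5$. The
double cover $\pi:D\to C$ is defined by a point $\alpha\in JC$ of order two. We
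write its involution as $\iota:x\mapsto\bar x$.

The \emph{dicyclic Prym} $P$ is the part of $J\tC$ on which the eigenvalues of
$a$ are primitive $2m$-th roots of unity. On $P$ the element $a$ generates the
cyclotomic field $K=\QQ(\zeta_{2m})$, and $Q_{4m}$ generates the quaternion
algebra
$$
F_m=K\oplus Kb,\qquad b^2=-1,
$$
whose center is the maximal real subfield $E$ of $K$. The algebras $F_2$ and
$F_3$ are the definite quaternion algebras over $\QQ$ of discriminants $2$ and
$3$. We have
$$
H^1(P,\CC)=\bigoplus_{\sigma:K\to\CC}V_\sigma,\qquad
V_\sigma=H^1(D,\chi_\sigma),\qquad \dim V_\sigma=8,
$$
where $\chi_\sigma$ is a local system of rank one and order $2m$.

The element $b$ gives an isomorphism $\iota^*\chi_\sigma\cong\chi_\sigma^{-1}$
and a non-degenerate form $q(v,w)=\psi(v,bw)$ on $V_\sigma$, where $\psi$ is the
polarization. This form is symmetric because $b^2=-1$. The local system
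$\pi_*\chi_\sigma$ comes from an embedding $Q_{4m}\subset SL(2,\CC)$, so its
determinant is trivial. Hence the class $\eta\in JD$ of the line bundle defined
by $\chi_\sigma$ satisfies $\Nm\eta=\alpha$.

For $m=2$ the next proposition is in \cite{vGV}, where it is also shown that the
covers form an irreducible family. We give a proof by degeneration, in the
manner of \cite{ADFIO}.

\subsection{Proposition.}\label{dom}
For $m=2,3$ there is an irreducible family of dicyclic Pryms which are split and
which dominate the family of split $8$-folds for $F_m$.

\ts
Let $\Gamma$ be the complete graph on the vertices $0,1,2,3$. Define a
$Q_{4m}$-cover $\tilde\Gamma\to\Gamma$ by giving the edges $12$, $23$, $31$ the
holonomies $a$, $b$, $a^m$, and the edges $10$, $20$, $30$ trivial holonomy. We
take for $C$ the boundary of a handlebody with core $\Gamma$, and for $\tC$ the
induced cover. The kernel of $H_1(\tC,\QQ)\to H_1(\tilde\Gamma,\QQ)$ is
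Lagrangian and $Q_{4m}$-stable, so $P$ is split.

The $F_m$-part of $H_1(\tilde\Gamma,\QQ)$ consists of the cycles with
coefficients $x_1,x_2,x_3,y_1,y_2,y_3\in F_m$ on the six edges, in the order
listed. The cycle conditions are
$$
y_1=-x_3-x_1,\quad y_2=x_1a-x_2,\quad y_3=x_2b-x_3,\quad y_1+y_2+y_3=0.
$$
So $x_1,x_2$ are free, and
\begin{align*}
2x_3&=-x_1(1-a)-x_2(1-b),\\
2y_3&=x_1(1-a)+x_2(1+b),\\
2y_1&=-x_1(1+a)+x_2(1-b).
\end{align*}
Modulo $|x_1|^2$ and $|x_2|^2$, the norm $|x_1r+x_2s|^2$ equals
$2\,{\rm Re}(x_1r\bar s\bar x_2)$. For $y_2,x_3,y_3,y_1$ the products $r\bar s$
are non-zero rational multiples of
$$
a,\qquad (1-a)(1+b),\qquad (1-a)(1-b),\qquad (1+a)(1+b),
$$
and these span $F_m$. Therefore the six quadratic forms $n_e$ given by the norms
of the edge coefficients are linearly independent.

Let the $t_e$ be smoothing parameters for the nodes of the stable curve with
rational components and dual graph $\Gamma$. The cover extends to an unramified
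cover of this curve. By the Picard-Lefschetz formula and the nilpotent orbit
theorem \cite{Sd}, the period matrix of $P$ near $t=0$ is a non-zero multiple of
$\sum_e(\log t_e)\,n_e$ plus a holomorphic function of $t$. Applying the
operators $t_e\,\partial/\partial t_e$, we see that the period map has rank $6$
for small $t$ with all $t_e\neq0$.
\qed

\section{The tetragonal construction}\label{tetra}

\subsection{The Prym surface.}
We write divisor classes additively. Let $\Theta\subset\Pic^4(D)$ be the theta
divisor, and put $u(x)=x-\bar x$. We recall some standard facts (\cite{Mu},
\cite[Chapter 12]{BL}). The kernel of $\Nm:JD\to JC$ has two components. One is
the abelian surface $B=(1-\iota)JD$, and the other contains $u(D)$. The two
components $B^+$, $B^-$ of $\Nm^{-1}(K_C)$ are the loci where $h^0$ is even and
odd. We have $\Theta|_{B^+}=2\Xi$ with $\Xi$ a principal polarization, and
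$u_*[D]$ has class $2\Xi$.

Let $B'$ and $B''$ be the components of $\Nm^{-1}(K_C+\alpha)$. A class $L$ in
$B^\pm$, $B'$ or $B''$ satisfies $L+\bar L=K_D$. If $h^0(L)=1$, we identify $L$
with its effective divisor, and for points $x\neq z$ of $D$ we have
\begin{equation}\label{eff}
L+x-z\in\Theta\quad\Longleftrightarrow\quad z\in L\ \text{ or }\ \bar x\in L.
\end{equation}
Indeed, if $z\notin L$ the left hand side means that $h^0(L+x)\geq2$. By
Riemann-Roch this is equivalent to $h^0(\bar L-x)\geq1$.

If $C$ is not hyperelliptic, $|K_C+\alpha|$ is a base point free pencil of degree
$4$. We call $(C,\alpha)$ \emph{good} if moreover each divisor in the pencil has
at least three distinct points. This is a Zariski open condition.

\subsection{Lemma.}\label{good}
The good pairs are dense among all pairs $(C,\alpha)$.

\ts
Let $C$ be a plane quartic and let $r,s$ be a basis of $H^0(K_C+\alpha)$. The
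sections $r^2,rs,s^2$ of $2K_C$ are given by independent conics $q_0,q_1,q_2$.
The quartic form $q_0q_2-q_1^2$ is not zero, since otherwise $q_0$ would be the
square of a linear form and $\alpha$ would be trivial. So it is an equation of
$C$, and moving the $q_i$ deforms $(C,\alpha)$. The zeroes of $\lambda r+\mu s$
are the common points of the conics $\lambda q_0+\mu q_1$ and
$\lambda q_1+\mu q_2$.

For fixed $(\lambda:\mu)$, the linear map from triples to such pairs of conics
is surjective. The pairs with fewer than three common points have codimension at
least two. Hence for a general triple no $(\lambda:\mu)\in\PP^1$ gives such a
pair.
\qed

\medskip
In the rest of this section $(C,\alpha)$ is good. We put
$$
D'=\Theta|_{B'},\qquad D''=\Theta|_{B''},\qquad
\phi:D\times D'\longrightarrow B'',\quad (x,L)\longmapsto L+u(x).
$$

\subsection{Lemma.}\label{curves}
\begin{enumerate}
\item $D'$ and $D''$ are smooth connected ample curves of genus $5$, and
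$h^0(L)=1$ for all their points $L$.
\item The curve $I=\{(x,L)\in D\times D':\bar x\in L\}$ is irreducible, and
$\phi^*D''=2I$.
\item The map $\phi$ is finite.
\end{enumerate}

\ts
Label a general fiber of $D\to C\to\PP^1$ by
$\pm\epsilon_1,\ldots,\pm\epsilon_4$. There are $12$ branch points, and each
local monodromy is the reflection in a root $\epsilon_i\pm\epsilon_j$. As $C$ is
connected, after changing signs the monodromy group contains $S_4$. As $D$ is
connected, it also contains the reflection in some $\epsilon_i+\epsilon_j$. So it
is the Weyl group of type $D_4$.

The $16$ divisors on $D$ which lift a general divisor of the pencil thus form
two orbits of length $8$. A reflection acts on each orbit by two transpositions.
So the lifts sweep out two irreducible curves of geometric genus $5$ in the
symmetric product $D^{(4)}$. These contain no linear system of positive
dimension, so $h^0=1$ on them and they inject into $\Pic^4(D)$. Replacing one
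point of a lift by its conjugate changes both the orbit and the component of
$\Nm^{-1}(K_C+\alpha)$. The images are therefore the supports of $D'$ and $D''$.
These divisors have class $2\Xi$ and arithmetic genus $5$, so they are reduced
and smooth. This proves (1).

The stabilizer of a lift is transitive on its four points. Hence $I$ is
irreducible, and it has degree $4$ over $D'$ and over $D$. By (\ref{eff}) it is
the support of $\phi^*D''$. The degree of $\phi^*D''$ on $\{x\}\times D'$ is
$(2\Xi)^2=8$, which gives (2).

Suppose that $\phi$ contracts a curve to a point $N$. Then $L_x=N-u(x)$ lies in
$D'$ for all $x$. Fix a general $x$, and let $\xi$ be the anti-invariant $1$-form
with divisor $L_x+\bar L_x$. It vanishes at the points of $L_x$, so it
annihilates the derivative of $x\mapsto L_x$. On the derivative of $u$ it takes
the value $2\xi(x)$. Hence $x\in L_x$ or $\bar x\in L_x$. So $I$ contains a curve
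of degree one over $D$, which contradicts its irreducibility.
\qed

\subsection{Proposition.}\label{cover}
After possibly interchanging $B'$ and $B''$, there is a smooth Galois cover
$Y\to B''$ with group $\langle a\rangle$ with the following properties. It is
branched exactly along $D''$, with inertia of order two. Its normalized pull-back
by $\phi$ is unramified, and restricts to $\tC\to D$ on each $D\times\{L\}$.

\ts
We first claim that for $N\in B^-$ the map $D\to B^+$, $x\mapsto N+u(x)$, pulls
$\cO(\Xi)$ back to $\bar N$. By continuity we may take $N$ general. Every class
in $B^-$ is effective, and the effective divisors with norm in $|K_C|$ form a
surface which is finite over $|K_C|$. So $h^0(N)=1$ and $N$ is reduced. By
(\ref{eff}) the pull-back of $\Xi$ has support $\bar N$. Its degree is
$2\Xi^2=4$, and the claim follows.

Let $\eta$ be as in \ref{dic}. Since $\Nm\eta=\alpha$, we have $\bar\eta=-\eta$,
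and we can name the components so that $B''+\eta=B^+$ and $B'+\eta=B^-$. Let
$\Xi_\eta=\Xi-\eta\subset B''$. By the claim, the class of $\phi^*\Xi_\eta-I$ on
$D\times\{L\}$ is
$$
(\bar L+\bar\eta)-\bar L=-\eta.
$$
So $2\Xi_\eta-D''\in\Pic^0(B'')$ pulls back to $-2\eta$, which has order $m$. The
pull-back map $\Pic^0(B'')\to JD$ is injective, because it is dual to
$1-\iota:JD\to B$, whose kernel $\pi^*JC$ is connected. Hence there is a rational
function $f$ on $B''$ with
$$
{\rm div}(f)=2m\,\Xi_\eta-mD'',\qquad
{\rm div}(\phi^*f)=2m\,(\phi^*\Xi_\eta-I).
$$
Let $Y$ be the normalization of the cover $w^{2m}=f$. It is smooth because $D''$
is. Its normalized pull-back is unramified, and on $D\times\{L\}$ it is the
cyclic cover defined by $\eta$, which is $\tC$.
\qed

\section{Triality is algebraic}\label{tri}

\subsection{Spinor partners.}
Let $P$ be a dicyclic Prym, or an $8$-fold of quaternion type for $F_2$ or $F_3$.
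Define $(V_\sigma,q)$ as in \ref{dic}. A \emph{spinor partner} of $P$ is an
abelian variety $P'$ with an action of $K$ such that, for every $\sigma$:
\begin{enumerate}
\item the eigenspace $S_\sigma\subset H^1(P',\CC)$ has
$\dim S_\sigma^{1,0}=\dim S_\sigma^{0,1}=4$;
\item there is a half spin representation
$\rho_\sigma:so(V_\sigma)=\wedge^2V_\sigma\to\End(S_\sigma)$ which is an
algebraic tensor on $P\times P'$.
\end{enumerate}

\subsection{The cycle.}\label{cycle}
Assume that $(C,\alpha)$ is good. The unramified cover of $D\times D'$ in
Proposition \ref{cover} is the contracted product of $\tC\to D$ and an
$\langle a\rangle$-cover $\tC'\to D'$. Fix $\sigma$. The covers $Y$, $\tC$ and
$\tC'$ define local systems of rank one $\cL$ on $B''\setminus D''$, $\chi$ on
$D$ and $\chi'$ on $D'$. The monodromy of $\cL$ around $D''$ is $-1$, and outside
$I$ we have flat isomorphisms
\begin{equation}\label{iso}
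\chi_x\otimes\chi'_L\;\cong\;\cL_{L+u(x)}.
\end{equation}
Consider the surface
$$
Z=\{(x,y,L,L')\in D\times D\times D'\times D':\ L'=L+u(x)+u(y)\}.
$$
Its equation can be written as $\phi(x,L)=\phi(\bar y,L')$, so $Z$ is isomorphic
to the fiber square of $\phi$. As $\phi$ is finite and flat, every component of
$Z$ is generically reduced and dominates $B''$. The diagonal of the fiber square
is the component
$$
Z_0=\{y=\bar x,\ L'=L\}.
$$
On a dense open subset of $Z$, the isomorphisms
\begin{equation}\label{sec}
\chi_x\otimes\chi'_L\;\cong\;\cL_{L+u(x)}\;\cong\;
\chi_{\bar y}\otimes\chi'_{L'}\;\cong\;\chi_y^{-1}\otimes\chi'_{L'}
\end{equation}
define a flat section $s$ of
$\chi^{-1}\boxtimes\chi^{-1}\boxtimes\chi'^{-1}\boxtimes\chi'$. The pair $(Z,s)$
has a class in $H^4$ with these coefficients. On $\tC^2\times\tC'^2$ it is the
sum of the components of the preimage of $Z$, weighted by the values of $s$. So
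it is algebraic.

The interchange $j$ of $x$ and $y$ acts on $Z$ and on the coefficient system.

\subsection{Lemma.}\label{sym}
On every component of $Z$ other than $Z_0$ we have $j^*s=s$.

\ts
We work on $W=D\times D\times B'$, with the two maps $\phi_1=L+u(x)$ and
$\phi_2=L+u(y)$ to $B''$, and the irreducible hypersurfaces
$$
W_0=\{x=y\},\qquad W_1=\{L\in D'\},\qquad W_2=\{L'\in D'\},
$$
where $L'=L+u(x)+u(y)$. Then $Z=W_1\cap W_2$. Outside the $\phi_i^{-1}(D'')$ we
have the local system
$$
\cK=(\phi_1^*\cL\otimes\chi_x^{-1})\otimes(\phi_2^*\cL\otimes\chi_y^{-1})^{-1}.
$$
On $W_0$ the two bracketed factors coincide. On $W_1$ both are identified with
$\chi'_L$ by (\ref{iso}). On $W_2$ both are identified with
$\chi_x^{-1}\otimes\chi_y^{-1}\otimes\chi'_{L'}$ by the last two isomorphisms in
(\ref{sec}). This gives flat trivializations $t_0,t_1,t_2$ of $\cK$ along
$W_0,W_1,W_2$. Both $t_1$ and $t_2$ agree with $t_0$ where $x=y$. By the
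definition of $s$, the equality $j^*s=s$ means that $t_1=t_2$.

Let $\theta$ be the theta function with divisor $\Theta$, and let $\cE$ be the
prime form of $D$. Fay's trisecant identity \cite[(45)]{Fay}, for the points
$x,y,\bar x,\bar y$, reads
\begin{align*}
&\theta(L+x-\bar x)\,\theta(L+y-\bar y)\,\cE(x,\bar y)\,\cE(y,\bar x)\\
&\qquad-\theta(L+x-\bar y)\,\theta(L+y-\bar x)\,\cE(x,\bar x)\,\cE(y,\bar y)\\
&\qquad\qquad=\theta(L)\,\theta(L')\,\cE(x,y)\,\cE(\bar y,\bar x).
\end{align*}
The first product divided by the second is a rational function $g$ on $W$. The
involution $N\mapsto K_D-\bar N$ preserves $\Theta$ and exchanges $L+x-\bar y$
with $L+y-\bar x$. So the two theta factors of the second product have the same
divisor $R$, and
$$
{\rm div}(g)=\phi_1^*D''+\phi_2^*D''+2\{y=\bar x\}-2R.
$$
Let $W^\circ$ be the complement of these four divisors, and put
$W_i^\circ=W_i\cap W^\circ$. On $W_0$ the only condition for lying in $W^\circ$
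is $\phi_1\notin D''$, so $W_0^\circ$ meets both $W_1$ and $W_2$. By Fay's
identity, $g=1$ on $W_0^\circ\cup W_1^\circ\cup W_2^\circ$.

Let $\cK_g$ be the local system on $W^\circ$ defined by $\sqrt g$. Then
$\cK\otimes\cK_g$ has no monodromy around the boundary divisors, so it extends to
$W$. It is trivial on $W_1^\circ$. As $D'$ is ample in $B'$, the map
$\pi_1(W_1^\circ)\to\pi_1(W)$ is onto. Hence $\cK\cong\cK_g$.

The choice $\sqrt g=1$ now gives a single flat trivialization $t$ of $\cK$ on
$W_0^\circ\cup W_1^\circ\cup W_2^\circ$. Scale it so that $t=t_0$ on $W_0^\circ$.
For $i=1,2$ the set $W_i^\circ$ is connected and meets $W_0^\circ$, so $t=t_i$ on
it. Thus $t_1=t_2$ on $Z\cap W^\circ$.

It remains to see that each component $Z_1\neq Z_0$ of $Z$ meets $W^\circ$. Both
$Z_1$ and $j(Z_1)$ dominate $B''$ under $\phi_1$. So at a general point of $Z_1$
we have $\phi_1,\phi_2\notin D''$, that is, $\bar x,\bar y\notin L$. Also
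$y\neq\bar x$, since $y=\bar x$ forces $L'=L$. By (\ref{eff}) this point does not
lie on $R$.
\qed

\subsection{Proposition.}\label{cliff}
If $(C,\alpha)$ is good, then the dicyclic Prym $P$ has a spinor partner.

\ts
Let $P'$ be the part of $J\tC'$ on which $a$ acts through $K$. Fix $\sigma$ and
put
$$
V=H^1(D,\chi),\qquad S=H^1(D',\chi'),\qquad T=H^2(B''\setminus D'',\cL).
$$
Since $\cL$ has non-trivial monodromy around $D''$, its cohomology equals its
cohomology with compact supports, and $T$ is an eigenspace of $H^2(Y,\CC)$. The
surface $B''\setminus D''$ is affine, so only $H^2$ is non-zero. Its Euler
characteristic is $8$, hence $\dim T=8$.

The finite map to $Y$ which lifts $\phi$ induces maps $\phi_*:V\otimes S\to T$
and $\phi^*:T\to V\otimes S$. For $v\in V$ let
$$
c(v)=\phi_*(v\otimes-):S\to T,\qquad
c'(v)=(q(v,-)\otimes1)\circ\phi^*:T\to S.
$$
The operator $\phi^*\phi_*$ is induced by the fiber square. So, up to a non-zero
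constant, the bilinear map $(v,w)\mapsto c'(w)c(v)$ is the K\"unneth component of
the class of $(Z,s)$ in $V^*\otimes V^*\otimes\End(S)$. In particular it is
algebraic.

The diagonal $Z_0$ acts as the identity of $V\otimes S$, so it contributes
$q(v,w)\,1_S$. The contribution of the other components is $j$-invariant by Lemma
\ref{sym}. As $V^*$ lies in odd degree, that contribution is alternating in $v$
and $w$. Therefore
$$
c'(v)\,c(v)=q(v,v)\,1_S .
$$
If $q(v,v)\neq0$, then $c(v)$ is injective, so $\dim S\leq8$. Thus $\chi'$ is
non-trivial, and $\dim S^{1,0}=\dim S^{0,1}=4$ by Riemann-Roch. Hence such a
$c(v)$ is bijective, and we also have $c(v)c'(v)=q(v,v)\,1_T$ for all $v$.

So $S\oplus T$ is a graded module of dimension $16$ over the Clifford algebra of
$V$. It is therefore the spinor module \cite[section 20.1]{FH}, and a multiple of
$v\wedge w\mapsto c'(v)c(w)-c'(w)c(v)$ is a half spin representation on $S$.
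\qed

\subsection{Theorem.}\label{partner}
Every dicyclic Prym, and every split $8$-fold of quaternion type for $F_2$ or
$F_3$, has a spinor partner.

\ts
By Lemma \ref{good} and Proposition \ref{dom}, the given variety is, up to
isogeny, a fiber $P_0$ of a polarized abelian scheme with $F_m$-action over a
smooth algebraic curve, whose other fibers are the Pryms of a family of covers of
good pairs. The construction of $\tC'$ and $Z$ is algebraic. After a finite base
change and after shrinking the base, it can be carried out over the complement of
$0$. We obtain a family $P'_t$, and relative cycles which induce the
$\rho_\sigma$.

The monodromy around $0$ is trivial on $V_\sigma$ and fixes $\rho_\sigma$. By
Schur's lemma it acts on $S_\sigma$ by a scalar, which is a root of unity by the
monodromy theorem. After a further base change it is trivial. By the criterion of
N\'eron-Ogg-Shafarevich, the family $P'_t$ then extends over $0$ as an abelian
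scheme with $K$-action. Hodge numbers are constant and cycle classes specialize
to cycle classes, so $P'_0$ is a spinor partner of $P_0$.
\qed

\section{Hodge groups of spin type}\label{groups}

\subsection{Definition.}
An abelian variety $A$ is of \emph{spin type of degree $d$} if there are
$\Ga$-submodules $\Sigma_1,\ldots,\Sigma_d$ of $H^1(A,\CC)$ such that:
\begin{enumerate}
\item $H^1(A,\CC)$ is isomorphic to a sum of copies of the $\Sigma_i$;
\item $\Sigma_i$ is the $16$-dimensional spinor module of a non-degenerate
quadratic space $T_i$ of dimension $8$, and $\Ga$ acts on it through $Spin(T_i)$;
\item ${\rm Aut}(\CC)$ permutes the isomorphism classes of the $G$-modules
$\Sigma_i$.
\end{enumerate}
By (1), $\Ga$ embeds in $\prod Spin(T_i)$. We write $G_i$ for the image of $G$ in
$Spin(T_i)$. A product of varieties of spin type is of spin type, and the degrees
add.

\subsection{Lemma.}\label{spintype}
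If $P'$ is a spinor partner of $P$, then $P\times P'$ is of spin type of degree
$[E:\QQ]$. The modules $\Sigma_i$ are the $V_\sigma\oplus S_\sigma$, with one
$\sigma$ chosen from each conjugate pair.

\ts
The group $\Ga$ preserves $V_\sigma$, $S_\sigma$, $q$ and $\rho_\sigma$. The half
spin representation $S_\sigma$ has an invariant symmetric form $q'$, unique up to
a scalar. So $G$ multiplies $q'$ by a character $\nu$, and $\nu^8$ is the square
of the determinant on $S_\sigma$. This determinant is trivial, since
$\wedge^8_KH^1(P',\QQ)$ has Hodge type $(4,4)$. As $G$ is connected, $\nu=1$. By
\ref{galg}, $\Ga$ fixes $q'$ too.

The stabilizer of $(q,q',\rho_\sigma)$ in $GL(V_\sigma)\times GL(S_\sigma)$ is
$Spin(V_\sigma)$. Indeed, an isometry of $V_\sigma$ of determinant $-1$ exchanges
the two half spin representations. An element of the stabilizer which is trivial
on $V_\sigma$ is $\pm1$ on $S_\sigma$, by Schur's lemma.

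Let $T_\sigma$ be the other half spin representation. By triality
\cite[section 20.3]{FH}, we have $Spin(V_\sigma)=Spin(T_\sigma)$, and
$V_\sigma\oplus S_\sigma$ is the spinor module of $T_\sigma$. This gives (2). An
$\langle a\rangle$-invariant polarization identifies
$V_{\bar\sigma}\oplus S_{\bar\sigma}$ with the dual of this self-dual module,
which gives (1). Finally, ${\rm Aut}(\CC)$ permutes the eigenspaces of $K$.
\qed

\subsection{Weights as functions.}\label{weights}
Let $A$ be of spin type, and let $h$ be the cocharacter of $G$ which acts on
$H^{p,q}$ with weight $p-q$. Choose a maximal torus of $G$ defined over $\QQ$.
Let $\Pi$ be the group of automorphisms of its character lattice generated by the
Weyl group and the Galois group. Let $\Omega$ be the $\Pi$-orbit of a cocharacter
of the torus which is conjugate to $h$. On any representation defined over $\QQ$,
each $\omega\in\Omega$ has the same weights as $h$.

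The span of $\Omega$ is stable under the Weyl group, so it is a Cartan subalgebra
of an ideal of ${\rm Lie}(G)$. This ideal contains the derivatives of all
${\rm Aut}(\CC)$-conjugates of $h$. These conjugates generate $G$, so the ideal
is ${\rm Lie}(G)$. We may therefore identify a weight $\lambda$ with the function
$\omega\mapsto\frac12\langle\lambda,\omega\rangle$ on $\Omega$. We call $\lambda$
a \emph{spin weight} if all its values are $\pm\frac12$.

Fix $i$, and let $\pm e_1,\ldots,\pm e_k$ be the non-zero weights of $T_i$, with
multiplicity. The weights of $\Sigma_i$ are all the sums
$\frac12(\pm e_1\pm\cdots\pm e_k)$. They occur in $H^1$, so they are spin
weights. Hence at each point of $\Omega$ exactly one $e_j$ is non-zero, and its
value there is $\pm1$. In other words, \emph{the supports of the $e_j$ form a
partition of $\Omega$}. In particular the $e_j$ are linearly independent.

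Let $\Lambda_i$ be the lattice spanned by the weights of $\Sigma_i$. It is the
character lattice of $G_i$, and $\Pi$ permutes the $\Lambda_i$. The Weyl group
acts on $\Lambda_i$ by signed permutations of the $e_j$, so it preserves the form
for which they are orthonormal. We write $M(\lambda)$ for the irreducible
$G$-module with extremal weight $\lambda$. The partition property has two
consequences.
\begin{enumerate}
\item[(a)] The spin weights in $\Lambda_i\otimes\QQ$ are exactly the weights of
$\Sigma_i$. They all have the same length, so $M(s)$ occurs in $\Sigma_i$ for
each such weight $s$.
\item[(b)] If $\lambda\in\Lambda_i\otimes\QQ$ has no zeroes on $\Omega$, then
$\frac12\sgn\lambda$ is a spin weight in $\Lambda_i$.
\end{enumerate}

\subsection{Proposition.}\label{image}
If $A$ is of spin type, then the image of $\Ga$ in $Spin(T_i)$ is $G_i$ for every
$i$.

\ts
Write $T=T_i$. The element $h(-1)$ acts as $-1$ on $\Sigma_i$, so $G_i$ contains
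the kernel of $Spin(T)\to SO(T)$. It suffices to compare the images in $SO(T)$.

The roots of $G_i$ are weights of $\wedge^2T$, so they are among the
$\pm e_j\pm e_l$ and $\pm e_j$. Join $j$ and $l$ if one of $\pm e_j\pm e_l$ is a
root, and let $J$ be a connected component of the resulting graph. After changing
signs along a spanning tree, the Weyl group contains all permutations of $J$, and
all $e_j-e_l$ with $j\neq l$ in $J$ are roots. If some $e_j$ with $j\in J$ is a
root, the roots supported on $J$ form the system $B_{|J|}$. If not, they form
$D_{|J|}$ or $A_{|J|-1}$, according as some $e_j+e_l$ is a root or not.

As the $e_j$ are independent, ${\rm Lie}(G_i)$ is the direct sum over $J$ of the
corresponding algebras $so(2|J|+1)$, $so(2|J|)$ or $gl(|J|)$. The weights
$\pm e_j$ with $j\in J$ are the extremal weights of the standard representation
in the first two cases, and of the standard representation and its dual in the
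third. So there is an orthogonal decomposition
$$
T=T^G\oplus\bigoplus_{J\text{ of type }B,D}T_J\oplus
\bigoplus_{J\text{ of type }A}(U_J\oplus U_J^*),
$$
and the image of $G$ in $SO(T)$ is $\prod SO(T_J)\times\prod GL(U_J)$.

This group is the stabilizer in $SO(T)$ of the following elements of $\wedge^*T$:
the vectors of $T^G$, a generator of each top exterior power of a $T_J$, and the
identity elements in $U_J\otimes U_J^*\subset\wedge^2T$. Clifford multiplication
gives an isomorphism of $Spin(T)$-modules
$$
\wedge^*T\cong\End(\Sigma_i).
$$
So these elements are $G$-invariant endomorphisms of a direct summand of
$H^1(A,\CC)$. By \ref{galg}, they are fixed by $\Ga$.
\qed

\subsection{Lemma.}\label{sum}
Let $\Lambda$ be an intersection of some of the $\Lambda_i$, and suppose that it
contains a spin weight. Let $\lambda\in\Lambda$ have all its values in
$\{-\frac n2,-\frac n2+1,\ldots,\frac n2\}$. Then there are spin weights
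$s_1,\ldots,s_n\in\Lambda$ such that $M(\lambda)$ occurs in
$M(s_1)\otimes\cdots\otimes M(s_n)$.

\ts
For $n=0$ there is nothing to prove. Let $n\geq1$, and let $s_0\in\Lambda$ be a
spin weight. The function $\lambda+\frac12s_0$ has no zeroes, and it has the sign
of $\lambda$ wherever $\lambda\neq0$. By \ref{weights}(b),
$s_n=\frac12\sgn(\lambda+\frac12s_0)$ is a spin weight in $\Lambda$. Moreover,
$\lambda-s_n$ satisfies the hypothesis for $n-1$. By induction,
$\lambda=s_1+\cdots+s_n$. It remains to apply the Parthasarathy-Ranga
Rao-Varadarajan theorem \cite{Ku}, which says that $M(\mu+\mu')$ occurs in
$M(\mu)\otimes M(\mu')$ for all weights $\mu$ and $\mu'$.
\qed

\medskip
Every element of $\Lambda_i$ has all its values in $\ZZ$ or all its values in
$\frac12+\ZZ$. So it satisfies the hypothesis on $\lambda$ for some $n$.

\subsection{Proposition.}\label{two}
If $A$ is of spin type of degree $d\leq2$, then $G=\Ga$. Hence the Hodge
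conjecture holds for all powers of $A$.

\ts
For $d=1$ this is Proposition \ref{image}. For $d=2$ that proposition gives
$G\subset\Ga\subset G_1\times G_2$. By Goursat's lemma, $G$ is the fiber product
of $G_1$ and $G_2$ over a common quotient $\bar G$. The weights of the
representations of $\bar G$ lie in $\Lambda=\Lambda_1\cap\Lambda_2$. If
$\Lambda=0$, then $\bar G$ is trivial and we are done.

Suppose that $\Lambda\neq0$. Since $\Pi$ permutes $\Lambda_1$ and $\Lambda_2$, it
preserves $\Lambda$. It is transitive on $\Omega$, so the functions in $\Lambda$
have no common zero. A general element of $\Lambda$ therefore has no zeroes, and
by \ref{weights}(b) there is a spin weight in $\Lambda$.

For each spin weight $s\in\Lambda$, the module $M(s)$ occurs both in $\Sigma_1$
and in $\Sigma_2$, so it is a representation of $\bar G$. By Lemma \ref{sum},
every irreducible representation of $\bar G$ occurs in a tensor product of these
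modules. So $\bar G$ acts faithfully on their sum. An element
$(g_1,g_2)\in\Ga$ commutes with the $G$-isomorphisms between the two copies of
each $M(s)$, by \ref{galg}. Thus $g_1$ and $g_2$ have the same image in $\bar G$,
and $(g_1,g_2)\in G$.
\qed

\subsection{The general Hodge conjecture.}
For a smooth projective variety $X$, this is the following statement \cite{Gr}.
If $H\subset H^k(X,\QQ)$ is a sub-Hodge structure with $H^{p,q}=0$ for $p<c$,
then $H$ restricts to zero outside a closed algebraic subset of codimension at
least $c$. We reduce it to the usual Hodge conjecture by finding $H$ in the
cohomology of degree $k-2c$ of another variety, as in \cite{Gr} and \cite{A2}.

\subsection{Proposition.}\label{ghc}
Let $A$ be of spin type of degree $1$, and let $X$ be an isogeny factor of a
power of $A$. Then the general Hodge conjecture holds for $X$.

\ts
We may assume that $H$ is irreducible. Put $n=k-2c$. If $n=0$, we apply
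Proposition \ref{two}, so let $n\geq1$.

Let $M(\lambda)$ be a constituent of $H\otimes\CC$. The weights of $h$ on
$H\otimes\CC$ lie in $\{-n,-n+2,\ldots,n\}$, and so do those of each
$\omega\in\Omega$. As $G=G_1$, we have $\lambda\in\Lambda_1$. By Lemma \ref{sum}
and \ref{weights}(a), $M(\lambda)$ occurs in $H^1(A,\CC)^{\otimes n}$. Hence
there is a surjective morphism of rational Hodge structures
$H^n(A^n,\QQ)\to H(c)$.

Let $N=\dim A^n$, and let $X'\subset A^n$ be a smooth linear section of dimension
$n$. By the hard Lefschetz theorem, $H$ is a quotient of a Tate twist of
$H^{2N-n}(A^n,\QQ)$, and the Gysin map $H^n(X',\QQ)\to H^{2N-n}(A^n,\QQ)$ is
onto. The quotient map is algebraic by Proposition \ref{two}. So $H$ is the image
of $H^n(X',\QQ)$ under a cycle of codimension $n+c$ on $X'\times X$. The support
of this cycle projects to a closed subset of $X$ of codimension at least $c$, and
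$H$ vanishes on its complement.
\qed

\section{The Hodge conjecture for every member}

\subsection{Theorem.}\label{main}
Let $P$ be any split abelian $8$-fold of quaternion type for the definite
quaternion algebra of discriminant $2$ or $3$. In particular, $P$ may be any
member of the family of \cite{vGV}.
\begin{enumerate}
\item The general Hodge conjecture, and so the Hodge conjecture, holds for $P^r$
for all $r$.
\item If $P_1$ and $P_2$ are two such $8$-folds, then the Hodge conjecture holds
for $P_1^r\times P_2^s$ for all $r$ and $s$.
\end{enumerate}

\ts
By Theorem \ref{partner} and Lemma \ref{spintype}, $P$ is a factor of an abelian
variety of spin type of degree $1$. So $P_1\times P_2$ is a factor of one of
degree $2$. Apply Propositions \ref{ghc} and \ref{two}.
\qed

\subsection{Multilinear classes.}
For a dicyclic Prym $P$, let $H^1(P^r,\CC)_\tau$ be the eigenspace for an
embedding $\tau$ of $E$. The \emph{$E$-multilinear classes} are the elements of
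the subspace $\wedge^k_EH^1(P^r,\QQ)$ of $H^k(P^r,\QQ)$, whose complexification
is $\bigoplus_\tau\wedge^kH^1(P^r,\CC)_\tau$.

\subsection{Theorem.}\label{main2}
Let $m\geq2$. Let $P$ be the dicyclic Prym, of dimension $4\varphi(2m)$, of any
connected unramified $Q_{4m}$-cover of any smooth curve of genus $3$.
\begin{enumerate}
\item All $E$-multilinear Hodge classes on all powers of $P$ are algebraic.
\item If $m\leq6$, then the Hodge conjecture holds for all powers of $P$.
\end{enumerate}

\ts
By Theorem \ref{partner} and Lemma \ref{spintype}, $P$ is a factor of an abelian
variety of spin type of degree $[E:\QQ]$. The groups $G$ and $\Ga$ act on
$H^1(P^r,\CC)_\tau$ through a single factor $Spin(T_i)$. By Proposition
\ref{image} they have the same invariants in its exterior algebra, and (1)
follows from \ref{galg}.

For $m=2,\ldots,6$ the field $E$ is $\QQ$, $\QQ$, $\QQ(\sqrt2)$, $\QQ(\sqrt5)$,
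$\QQ(\sqrt3)$. So (2) follows from Proposition \ref{two}.
\qed

\subsection{Remark.}\label{open}
One would like the Hodge conjecture for every abelian variety of quaternion type.
Our construction does not reach the complete families of $8$-folds for other
quaternion algebras or for non-split forms, nor complete families in higher
dimension. For $m\geq7$ we do not prove the algebraicity of Hodge classes which
involve several embeddings of $E$. The proof of Proposition \ref{two} fails
there: the intersection of two of the lattices $\Lambda_i$ need not be stable
under $\Pi$, and there may be relations among three or more of them.

\begin{thebibliography}{ADFIO}

\bibitem[A1]{A1} S. Abdulali, {\it Abelian varieties of type III and the Hodge
conjecture}, Internat. J. Math. 10 (1999), 667--675.

\bibitem[A2]{A2} S. Abdulali, {\it Abelian varieties and the general Hodge
conjecture}, Compositio Math. 109 (1997), 341--355.

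\bibitem[ADFIO]{ADFIO} V. Alexeev, R. Donagi, G. Farkas, E. Izadi, A. Ortega,
{\it The uniformization of the moduli space of principally polarized abelian
6-folds}, J. Reine Angew. Math. 761 (2020), 163--217.

\bibitem[An]{An} Y. Andr\'e, {\it Une introduction aux motifs}, Panoramas et
Synth\`eses 17, Soc. Math. France, 2004.

\bibitem[BL]{BL} C. Birkenhake, H. Lange, {\it Complex abelian varieties}, second
edition, Springer, 2004.

\bibitem[Do]{Do} R. Donagi, {\it The fibers of the Prym map}, Contemp. Math. 136
(1992), 55--125.

\bibitem[Fay]{Fay} J. Fay, {\it Theta functions on Riemann surfaces}, Lecture
Notes in Math. 352, Springer, 1973.

\bibitem[Fl]{Fl} S. Floccari, {\it K3 surfaces associated with varieties of
generalized Kummer type}, Geom. Topol. 30 (2026), 1129--1154.

\bibitem[FH]{FH} W. Fulton, J. Harris, {\it Representation theory}, Springer,
1991.

\bibitem[vGV]{vGV} B. van Geemen, A. Verra, {\it Quaternionic Pryms and Hodge
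classes}, Topology 42 (2003), 35--53; arXiv:math/0103111.

\bibitem[Gr]{Gr} A. Grothendieck, {\it Hodge's general conjecture is false for
trivial reasons}, Topology 8 (1969), 299--303.

\bibitem[KSTT]{KSTT} K. Koike, H. Shiga, N. Takayama, T. Tsutsui, {\it Study on
the family of K3 surfaces induced from the lattice
$(D_4)^3\oplus\langle-2\rangle\oplus\langle2\rangle$}, arXiv:math/0003145.

\bibitem[Ku]{Ku} S. Kumar, {\it Proof of the Parthasarathy-Ranga Rao-Varadarajan
conjecture}, Invent. Math. 93 (1988), 117--130.

\bibitem[Li]{Li} D. Lieberman, {\it Numerical and homological equivalence of
algebraic cycles on Hodge manifolds}, Amer. J. Math. 90 (1968), 366--374.

\bibitem[Ly]{Ly} S. Lysenko, {\it Moduli of metaplectic bundles on curves and
theta-sheaves}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006), 415--466.

\bibitem[Ma]{Ma} E. Markman, {\it Cycles on abelian $2n$-folds of Weil type from
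secant sheaves on abelian $n$-folds}, arXiv:2502.03415.

\bibitem[Mi]{Mi} J. S. Milne, {\it On the Hodge, Tate, and standard conjectures
for abelian varieties}, arXiv:2612.32557.

\bibitem[Mu]{Mu} D. Mumford, {\it Prym varieties I}, in: Contributions to
analysis, Academic Press, 1974, 325--350.

\bibitem[O1]{O1} OpenAI, {\it The rational Hodge conjecture for CM abelian
varieties}; {\it Weil classes and Hodge classes on abelian powers}; {\it Abelian
covers, Gale correspondences, and the Hodge conjecture for powers}, preprints,
github.com/openai/math, 2026.

\bibitem[O2]{O2} OpenAI, {\it Algebraicity of Weil classes on split abelian
eightfolds}; {\it Algebraicity of Kuga--Satake correspondences for K3 surfaces},
preprints, withdrawn on 7 October 2026.

\bibitem[P]{P} K. Paranjape, {\it Abelian varieties associated to certain K3
surfaces}, Compositio Math. 68 (1988), 11--22.

\bibitem[Sch]{Sch} U. Schlickewei, {\it The Hodge conjecture for self-products of
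certain K3 surfaces}, J. Algebra 324 (2010), 507--529.

\bibitem[Sd]{Sd} W. Schmid, {\it Variation of Hodge structure: the singularities
of the period mapping}, Invent. Math. 22 (1973), 211--319.

\bibitem[S]{S} C. Schoen, {\it Hodge classes on self-products of a variety with
an automorphism}, Compositio Math. 65 (1988), 3--32.

\bibitem[Va]{Va} M. Varesco, {\it The Hodge conjecture for powers of K3 surfaces
of Picard number 16}, arXiv:2203.09778; {\it Hodge similarities, algebraic
classes, and Kuga--Satake varieties}, Math. Z. 305 (2023).

\bibitem[Z]{Z} Yu. G. Zarhin, {\it Hodge groups of K3 surfaces}, J. Reine Angew.
Math. 341 (1983), 193--220.

\end{thebibliography}

\end{document}
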